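# Barycentric subdivision: a continuous limit density, and sharp laws for the shape and the largest angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diaconis and Miclo proved that random barycentric subdivision flattens a triangle, that the largest angle tends to $\pi$ in probability, and that the shape accumulates at every flat triangle. They left open whether the limit law of the shape is absolutely continuous. We prove that it has a strictly positive, Hölder continuous density. From this we deduce sharp forms of their theorems on the angle and the limit set, each with a necessary and sufficient summability test. The proof uses the arithmetic of the subdivision matrices at the primes 2 and 3, and the Kim–Sarnak bound for Hecke operators.

## 1. Introduction

The medians cut a triangle into six triangles. Choose one uniformly and iterate, obtaining a Markov chain $\triangle_n$. Normalize $\triangle_n$ by a similarity so that its longest edge joins $(0,0)$ to $(1,0)$ and its third vertex is $(X_n,Y_n)$, with $0\le X_n\le 1/2$ and $Y_n\ge0$. Let $A_n$ be its largest angle. The procedure also acts on flat triangles ($Y=0$), where it defines a Markov chain on $[0,1/2]$.

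### Previous results

The main theorems of Diaconis and Miclo [DM] state that:

1. $Y_n\to0$ exponentially fast, almost surely;
2. $A_n\to\pi$ in probability;
3. the limit set of $(X_n)$ is almost surely $[0,1/2]$.

They also show that the flat chain has a unique stationary law $\mu$, which has full support and no atoms. They leave open whether $\mu$ is absolutely continuous, and they suggest that $\mu([0,\eta])=O(\eta)$ [DM, Introduction and Remark 19].

The chain is driven by a product of random $2\times2$ matrices, an approach going back to Bárány, Beardon and Carne [BBC]. The rate of flattening is given by the Lyapunov exponent $\chi$. Hough [H] bounded $\chi$ explicitly, and exact almost sure rates are the subject of Klöckner's thesis [Kl].

The strongest results on $\mu$ that I know of come from the general theory of stationary measures.

- Guivarc'h's theorem [G] gives $\mu(I)\le C|I|^{\delta}$ for all intervals $I$ and some $\delta>0$. This already yields $A_n\to\pi$ almost surely. I claim no novelty for that fact or for exponential rates.
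- The Hochman–Solomyak formula [HS] gives $\dim\mu=\min(1,h/2\chi)$, where $h$ is the random walk entropy. This equals $1$ here, but dimension one does not imply absolute continuity.

Absolute continuity is known for other finitely supported walks. These include typical members of certain families [BPS], suitable walks very close to the identity [B, BQ], and walks for which $h/\chi$ exceeds a sufficiently large constant [Ki]. To my knowledge, none of these results has been shown to cover barycentric subdivision.

### New results

**Theorem 1.** *The measure $\mu$ has a density $\rho$ that is strictly positive and $\beta$-Hölder continuous on $[0,1/2]$, for some $\beta>0$.*

In particular $\mu([0,\eta])=\rho(0)\eta+O(\eta^{1+\beta})$ with $\rho(0)>0$. So both questions above are settled.

**Theorem 2.** *There are constants $C,c>0$ such that the following hold for every non-flat initial triangle.*

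**(a) Local limit law.** *For every $n$ and every interval $I\subset[0,1/2]$,*
$$\Big|\mathbb P(X_n\in I)-\int_I\rho\Big|\le Ce^{-cn}.$$

**(b) The limit set.** *For any sequence of intervals $I_n\subset[0,1/2]$,*
$$\mathbb P(X_n\in I_n\text{ infinitely often})=\begin{cases}0&\text{if }\sum|I_n|<\infty,\\ 1&\text{if }\sum|I_n|=\infty.\end{cases}$$
*In the second case, $\#\{n\le N:X_n\in I_n\}\sim\sum_{n\le N}\int_{I_n}\rho$ almost surely.*

**(c) The largest angle.** *For every $n$ and every $t\ge1$,*
$$\Big|\mathbb P(\pi-A_n>tY_n)-\frac{\rho(0)}t\Big|\le C\,(t^{-1-\beta}+e^{-cn}).$$
*For any sequence $t_n\ge1$,*
$$\mathbb P(\pi-A_n>t_nY_n\text{ infinitely often})=\begin{cases}0&\text{if }\sum1/t_n<\infty,\\ 1&\text{if }\sum1/t_n=\infty.\end{cases}$$

For example, fix any $a\in[0,1/2]$. Almost surely $|X_n-a|<1/(n\log n)$ infinitely often, and $\pi-A_n>(n\log n)Y_n$ infinitely often. Both statements fail if $\log n$ is replaced by $(\log n)^{1+\varepsilon}$.

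### Method

As in [B, BQ], we show that the transfer operator contracts high frequencies in a Sobolev space. Here the contraction comes from arithmetic. Products of $n$ subdivision matrices occupy a fairly large part of the integer matrices of their determinant (§3). Those matrices satisfy a large sieve inequality (§4). This use of Hecke operators and positivity is in the spirit of [LPS, SX]. Two rounds of $L^q$ interpolation then give continuity (§5).

Apart from a few explicit constants, the only numerical input is a table of 18 values of an elementary function.

Throughout,
$$\alpha=0.61>\tfrac12+\tfrac7{64},\qquad \ell=0.174.$$
The notation $\lesssim$ hides constants that may depend on fixed exponents, but never on $n$.

## 2. The matrices

Let $V=\{e\in\mathbb R^3:e_1+e_2+e_3=0\}$ with its Euclidean norm, and let $V_{\mathbb Z}=V\cap\mathbb Z^3$. Let $\mathbf P\cong\mathbb R/\pi\mathbb Z$ be the projective line of $V$, and put $G=\mathrm{PGL}(V)$. When taking real lengths and norms, we represent elements of $G$ by matrices of determinant $\pm1$. The absolute derivative of $g\in G$ on $\mathbf P$ is
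$$J(g,x)=|x|^2/|gx|^2 .$$
It satisfies $J(gh,x)=J(g,hx)J(h,x)$ and $\max_xJ(g,x)=\|g\|^2$.

For $i\ne k$ in $\{1,2,3\}$ define
$$R_{ik}e=(2e_i,\,-e_i+3e_k,\,-e_i-3e_k).$$
These maps send $V_{\mathbb Z}$ into itself and have determinant $\pm6$. They are the six maps $R\sigma$, where $R=R_{12}$ and $\sigma\in S_3$ permutes coordinates. After normalization, $|R_{ik}e|^2=e_i^2+3e_k^2$. The squared singular values are $(4\pm\sqrt7)/3$, so $\|R_{ik}\|^2<2.3$.

Represent a triangle by its three edge vectors $f\in V\otimes\mathbb C$, with vertices $0,f_1,-f_3$. The child with vertices $0$, $f_1/2$ and the centroid has edge vectors
$$\big(f_1/2,\ (f_2-f_3)/6,\ (f_3-f_1)/3\big)=R^{-1}f.$$
Hence $\triangle_n$ has the shape of $g_nf$, where $g_n=R^{-1}\sigma_n\cdots R^{-1}\sigma_1$ and the $\sigma_j$ are independent and uniform in $S_3$. Flat triangles correspond to points of $\mathbf P$.

Let $p_n$ be the law on $G$ of a product of $n$ independent uniform matrices $R_{ik}$. Define
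$$\mathcal L_rf(x)=\frac16\sum_{i\ne k}J(R_{ik},x)^rf(R_{ik}x),\qquad\text{so that}\qquad \mathcal L_r^nf(x)=\sum_\gamma p_n(\gamma)J(\gamma,x)^rf(\gamma x).$$
The operator $\mathcal L_1$ transports densities under the chain $x\mapsto\sigma R^{-1}x$. It preserves integrals.

**Lemma 3.**

(a) *For all sufficiently small $\eta>0$, $\ \sum_\gamma p_n(\gamma)\|\gamma\|^{2\eta}\le2e^{\ell\eta n}$.*

(b) *There are $\tau,c>0$ such that $\mathbb E|g_nw|^{-\tau}\le e^{-cn}$ for all unit vectors $w\in V$.*

*Proof.* (a) For a unit vector $e$, put $a_i=e_i^2$ and $t=a_1a_2a_3$. Then $\sum a_i=1$, $\sum_{i<k}a_ia_k=1/4$ and $0\le t\le1/54$. Also $a_ia_k=(a_j-1/2)^2$ when $i,j,k$ are distinct. Therefore
$$\prod_{i\ne k}(a_i+3a_k)=\prod_j(7a_j^2-10a_j+4)=\frac94+\frac{51}2t+343t^2\le\Big(\frac{91}{54}\Big)^2 .$$
So the mean of $\log|R_{ik}e|^2$ is at most $\frac13\log\frac{91}{54}=0.17395\ldots<\ell$. By Taylor expansion, for small $\eta$ the mean of $|R_{ik}e|^{2\eta}$ is at most $e^{\ell\eta}$, uniformly in $e$. Iterate this bound and sum over an orthonormal basis.

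(b) We have $|R^{-1}w|^2=\frac76|1-7^{-1/2}\zeta|^2$, where $\zeta=e^{2i\theta}$ and $\theta$ is the angle between $w$ and the most contracted direction. Cyclic permutations multiply $\zeta$ by cube roots of unity. The product of the three corresponding values is
$$(7/6)^3\,|1-7^{-3/2}\zeta^3|^2>1.4 .$$
Thus the mean of $\log|R^{-1}\sigma w|$ is uniformly positive. Expand and iterate as in (a). ∎

## 3. Two collision estimates

For $\gamma\in G$ with a rational representative, let $m(\gamma)$ be the absolute determinant of its primitive integral representative, with respect to $V_{\mathbb Z}$.

**Proposition 4.** *If $p_n(\gamma)>0$, then $m(\gamma)=3^n2^{d}$ with $0\le d\le n$. Moreover,*
$$\sum_\gamma p_n(\gamma)^2m(\gamma)^\alpha\lesssim0.656^n, \tag{1}$$
$$\sup_{x\in\mathbf P}\ \sum_\gamma p_n(\gamma)^2m(\gamma)^\alpha J(\gamma,x)^{2.4}\lesssim0.99^n. \tag{2}$$

The rest of this section is the proof.

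### 3.1. A recursion

Modulo 3 we have $R_{ik}e\equiv-e_i(1,1,1)$. So a product whose rightmost factor is $R_{ik}$ acts modulo 3 as $e\mapsto\pm e_i(1,1,1)$. It is nonzero modulo 3 and has determinant $\pm6^n$. This proves the assertion about $m(\gamma)$.

Two products of length $n$ that agree in $G$ agree up to sign as matrices. The kernel modulo 3 determines $i$, so $\gamma$ determines $i$. Consequently
$$p_n(\gamma)^2=\frac1{36}\sum_i\Big(\sum_{k\ne i}p_{n-1}(\gamma R_{ik}^{-1})\Big)^2. \tag{3}$$

Let $v$ be the 2-adic valuation. For a vector, $v$ means the least valuation of a coordinate. For rational $\gamma$ and a nonzero rational vector $\xi\in V$, put
$$\kappa(\gamma,\xi)=v(\det\gamma)-2v(\gamma\xi)+2v(\xi).$$
This is unchanged by rational rescaling of $\gamma$ or $\xi$, and $\kappa(\gamma\gamma',\xi)=\kappa(\gamma,\gamma'\xi)+\kappa(\gamma',\xi)$.

The primitive integer multiple of $\xi$ has exactly one even coordinate. Call its index the *mark* of $\xi$. The formula for $R_{ik}$ gives two cases.

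- If the mark is in $\{i,k\}$, then $\kappa(R_{ik},\xi)=1$, and $R_{ik}\xi$ has mark $1$.
- If the mark is the third index, then $\kappa(R_{ik},\xi)=-1$, and $R_{ik}\xi$ has mark $2$ or $3$.

For real parameters $a,b$ and $e\in V\setminus\{0\}$, set
$$F_n(e,\xi)=\Big(\sum_\gamma p_n(\gamma)^2\,|\gamma e|^{-2a}\,2^{b\kappa(\gamma,\xi)}\Big)^{1/2}.$$
By (3) and Minkowski's inequality,
$$F_n(e,\xi)^2\le\frac1{36}\sum_i\Big(\sum_{k\ne i}2^{b\kappa(R_{ik},\xi)/2}\,F_{n-1}\big(6^{-1/2}R_{ik}e,\,R_{ik}\xi\big)\Big)^2, \tag{4}$$
where $R_{ik}$ denotes the integral matrix.

### 3.2. Proof of (1)

Take $a=0$ and $b=-1-\alpha$, and put $u=2^{(1+\alpha)/2}$. In (4), if $i$ is the mark, both weights are $u^{-1}$. For each of the other two values of $i$, the weights are $u$ and $u^{-1}$. Hence $F_n^2\le\lambda^n$, where
$$\lambda=\frac{4u^{-2}+2(u+u^{-1})^2}{36}=0.33529\ldots$$

Now average over representatives $\xi$ of the classes in $V_{\mathbb Z}/2^nV_{\mathbb Z}$ that are nonzero modulo 2. Let $\gamma$ be primitive with $m(\gamma)=3^n2^d$. Its Smith normal form is $\mathrm{diag}(1,m(\gamma))$. So a proportion at least $\frac232^{-d}$ of these $\xi$ satisfy $v(\gamma\xi)\ge d$, and for them $\kappa(\gamma,\xi)\le-d$. The average of $2^{b\kappa(\gamma,\xi)}$ is therefore at least $\frac232^{\alpha d}$.

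Since $3^\alpha\lambda=0.6553\ldots<0.656$, this proves (1).

### 3.3. Proof of (2)

Take $a=2.4$ and $b=\alpha$. The two weights in (4) are then $2^{\alpha/2}<1.236$ and $2^{-\alpha/2}<0.81$. We construct a test function for this recursion.

The absolute values of the coordinates of $e\ne0$ are $\Lambda x,\ \Lambda(1-x),\ \Lambda$ in some order, with $0\le x\le1/2$. Say that these coordinates have types $\mathsf S,\mathsf M,\mathsf L$ (short, middle, long). Define three continuous functions, affine on $[0,1/5]$ and on $[1/5,1/2]$, by the following values.

| $x$ | $0$ | $1/5$ | $1/2$ |
|---|---|---|---|
| $N_{\mathsf S}$ | 1.013 | 0.919 | 0.870 |
| $N_{\mathsf M}$ | 1.040 | 0.925 | 0.870 |
| $N_{\mathsf L}$ | 1.040 | 0.967 | 0.957 |

If the $j$-th coordinate of $e$ has type $\mathsf T$, put
$$H(e,j)=(\Lambda N_{\mathsf T}(x))^{-2.4}.$$
This is unambiguous in case of ties, and it is comparable to $|e|^{-2.4}$. Note that $N_{\mathsf S}\le N_{\mathsf M}\le N_{\mathsf L}$.

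By homogeneity take $\Lambda=1$, and name the indices by their types. The next table describes the vector $R_{ik}e$, whose coordinates have absolute values $2|e_i|$ and $\big||e_i|\pm3|e_k|\big|$. It lists:

- the largest and smallest absolute values, $\Lambda_{ik}$ and $\lambda_{ik}$;
- the type $\mathsf T'$ of the first coordinate;
- the shorter type $\mathsf T''$ among the other two coordinates.

| $(i,k)$ | $\Lambda_{ik}$ | $\lambda_{ik}$ | $\mathsf T'$ | $\mathsf T''$ |
|---|---|---|---|---|
| $\mathsf{S,M}$ | $3-2x$ | $2x$ | $\mathsf S$ | $\mathsf M$ |
| $\mathsf{S,L}$ | $3+x$ | $2x$ | $\mathsf S$ | $\mathsf M$ |
| $\mathsf{M,S}$ | $\max(2-2x,1+2x)$ | $\lvert1-4x\rvert$ | $\mathsf L$ if $x\le\frac14$, else $\mathsf M$ | $\mathsf S$ |
| $\mathsf{M,L}$ | $4-x$ | $2-2x$ | $\mathsf S$ | $\mathsf M$ |
| $\mathsf{L,S}$ | $\max(2,1+3x)$ | $\lvert1-3x\rvert$ | $\mathsf L$ if $x\le\frac13$, else $\mathsf M$ | $\mathsf S$ |
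| $\mathsf{L,M}$ | $4-3x$ | $2-3x$ | $\mathsf M$ | $\mathsf S$ |

For a mark of type $\mathsf T$, put
$$w_{ik}=6^{1.2}\times\begin{cases}1.236\,\big(\Lambda_{ik}N_{\mathsf T'}(\lambda_{ik}/\Lambda_{ik})\big)^{-2.4}&\text{if }\mathsf T\in\{i,k\},\\[2pt] 0.81\,\big(\Lambda_{ik}N_{\mathsf T''}(\lambda_{ik}/\Lambda_{ik})\big)^{-2.4}&\text{otherwise,}\end{cases}$$
and
$$w_i=\sum_{k\ne i}w_{ik},\qquad \Phi_{\mathsf T}(x)=\frac{N_{\mathsf T}(x)^{4.8}}{12}\big(w_{\mathsf S}^2+w_{\mathsf M}^2+w_{\mathsf L}^2\big).$$
Suppose that $F_{n-1}(e,\xi)^2\le K\,H(e,\operatorname{mark}\xi)^2$ for all $e,\xi$. Then (4) gives the same bound for $F_n$, with $K$ multiplied by $\frac13\max_{\mathsf T,x}\Phi_{\mathsf T}(x)$.

**Claim.** $\Phi_{\mathsf T}(x)<1.51$ for all $\mathsf T$ and all $x\in[0,1/2]$.

Cut $[0,1/2]$ at $\frac16,\frac15,\frac14,\frac13$. These points include all interior points at which a formula in the table changes, and all interior solutions of $\lambda_{ik}/\Lambda_{ik}=1/5$. So on each of the five intervals, $N_{\mathsf T}(x)$ and all the expressions $\Lambda_{ik}N_\bullet(\lambda_{ik}/\Lambda_{ik})$ are positive affine functions of $x$.

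On such an interval, $N_{\mathsf T}$ has positive intercept, so $y=x/N_{\mathsf T}(x)$ is a monotone coordinate. Any affine function of $x$, divided by $N_{\mathsf T}(x)$, is affine in $y$. Hence each $N_{\mathsf T}(x)^{2.4}w_{ik}$ is a positive convex function of $y$, and so is $\Phi_{\mathsf T}$.

It therefore suffices to check the endpoints. Each entry below gives the rounded values of $(w_{\mathsf S},w_{\mathsf M},w_{\mathsf L})$, followed by $\Phi_{\mathsf T}(x)$ in bold.

| $x$ | $\mathsf T=\mathsf S$ | $\mathsf T=\mathsf M$ | $\mathsf T=\mathsf L$ |
|---|---|---|---|
| $0$ | (1.47, 2.58, 2.58) **1.376** | (1.19, 2.77, 2.37) **1.479** | (1.19, 2.37, 2.77) **1.479** |
| $1/6$ | (1.86, 3.75, 2.65) **1.479** | (1.59, 3.95, 2.36) **1.496** | (1.44, 3.07, 2.90) **1.499** |
| $1/5$ | (1.97, 3.86, 2.67) **1.441** | (1.70, 4.06, 2.37) **1.433** | (1.52, 3.10, 2.93) **1.455** |
| $1/4$ | (2.17, 4.04, 2.58) **1.473** | (1.90, 4.24, 2.30) **1.472** | (1.66, 3.14, 2.86) **1.465** |
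| $1/3$ | (2.49, 4.16, 2.48) **1.465** | (2.23, 4.37, 2.25) **1.471** | (1.87, 3.12, 2.81) **1.462** |
| $1/2$ | (3.48, 3.24, 2.36) **1.203** | (3.24, 3.48, 2.36) **1.203** | (2.51, 2.51, 2.84) **1.392** |

This proves the claim. By induction, $F_n(e,\xi)^2\lesssim(1.51/3)^n$ for unit vectors $e$.

Finally, fix three integer vectors representing the nonzero classes of $V_{\mathbb Z}/2V_{\mathbb Z}$. A primitive $\gamma$ is nonzero modulo 2 on at least one of them, and for that vector $\kappa(\gamma,\xi)=d$. Summing over the three vectors bounds the left side of (2) by a constant times $(3^\alpha\cdot1.51/3)^n$. Since $3^{-0.39}\cdot1.51=0.9837\ldots<0.99$, the proposition follows. ∎

## 4. A large sieve inequality at high frequency

Use a basis of $V_{\mathbb Z}$ to identify $G$ with $\mathrm{PGL}_2(\mathbb R)$, and put $\Gamma=\mathrm{PGL}_2(\mathbb Z)$. The group $G$ acts isometrically on the upper half-plane. Let $o$ be the point fixed by the orthogonal group of $V$, so that $\operatorname{dist}(o,go)=\log\|g\|^2$. Define
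$$\operatorname{ht}(g)=\max_{\delta\in\Gamma}\operatorname{Im}(\delta go).$$
We use three elementary facts about the modular group.

- $\sqrt3/2\le\operatorname{ht}(g)\lesssim\|g\|^2$.
- If $\operatorname{Im}(go)\ge1$, then $\operatorname{ht}(g)=\operatorname{Im}(go)$.
- For a fixed compact set $\mathcal C\subset G$, we have $\#\{\delta\in\Gamma:\delta g\in k\mathcal C\}\lesssim\operatorname{ht}(k)$, uniformly in $g,k\in G$.

Let $\mathcal M_m\subset G$ be the image of the integer matrices of determinant $\pm m$. The set $\Gamma\backslash\mathcal M_m$ has representatives $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ with $ad=m$ and $0\le b<d$. The Hecke operator
$$T_mF(g)=\sum_{\gamma\in\Gamma\backslash\mathcal M_m}F(\gamma g)$$
acts on $L^2(\Gamma\backslash G)=L^2(\mathrm{SL}_2(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb R))$. The one deep result we need is the following.

**Hecke bound.** *On functions of mean zero, $\|T_m\|\le\sigma_0(m)\,m^{1/2+7/64}$, where $\sigma_0(m)$ is the number of divisors of $m$. In particular this norm is $O(m^\alpha)$.*

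This follows from the spectral decomposition, Deligne's bound for holomorphic forms, and the Kim–Sarnak bound [KS] for Maass forms. See [GM] for the passage from eigenvalue bounds to the operator norm. Applied coordinatewise, it also holds for functions with values in a Hilbert space.

Define unitary operators on $L^2(\mathbf P)$ by
$$U(g)f(x)=J(g,x)^{1/2}f(gx).$$
They satisfy $U(gh)=U(h)U(g)$.

**Lemma 5.** *If $f_\nu\to0$ weakly in $L^2(\mathbf P)$ and $\mathcal C\subset G$ is compact, then*
$$\sup_{\|\varphi\|\le1}\int_{\mathcal C}|\langle U(g)f_\nu,\varphi\rangle|^2\,dg\longrightarrow0 .$$

*Proof.* By splitting $f_\nu$ in two, we may assume that all the $f_\nu$ are supported in a fixed half of $\mathbf P$. Choose an affine coordinate in which this half is bounded. Then $L^2(\mathbf P)$ is unitarily identified with $L^2(\mathbb R)$, and the map $s(y)=ay+b$ acts by $U(s)f(y)=\sqrt a\,f(ay+b)$. Weak convergence and bounded support imply that $\hat f_\nu\to0$ locally uniformly.

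By Plancherel's theorem in $b$,
$$\int_1^2\!\!\int_{\mathbb R}|\langle U(s)f_\nu,\varphi\rangle|^2\,db\,da=\int_{\mathbb R}|\hat f_\nu(t)|^2\int_1^2a\,|\hat\varphi(at)|^2\,da\,dt .$$
Splitting at $|t|=K$, the right side is at most $\sup_{|t|\le K}|\hat f_\nu(t)|^2+2\|f_\nu\|^2/K$. So it tends to zero, uniformly in $\|\varphi\|\le1$.

Let $\mathcal S$ be the set of maps $s$ with $1\le a\le2$ and $0\le b\le1$. For each $s\in\mathcal S$, the substitution $g=sh$ gives
$$\int_{\mathcal C}|\langle U(g)f_\nu,\varphi\rangle|^2dg\le\int_{\mathcal S^{-1}\mathcal C}|\langle U(s)f_\nu,U(h)^*\varphi\rangle|^2dh .$$
Average over $s\in\mathcal S$ and apply the uniform estimate just proved. ∎

**Proposition 6.** *Fix a compact set $\Omega\subset G$. Suppose that $3^n$ divides $m$, and that $k\in G$ satisfies $\operatorname{ht}(k)\le3^n$. If $\|f_\nu\|,\|\varphi_\nu\|\le1$ and $f_\nu\to0$ weakly, then*
$$\limsup_{\nu\to\infty}\sum_{\gamma\in\mathcal M_m,\ \gamma k\in\Omega}|\langle U(\gamma k)f_\nu,\varphi_\nu\rangle|^2\lesssim m^\alpha\operatorname{ht}(k)^{0.4}. \tag{5}$$
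*The implied constant depends only on $\Omega$.*

*Proof.* **Step 1.** We first prove the bound $m^\alpha\operatorname{ht}(k)^{1/2}$, for all $m$ and $k$.

Write $\Pi[f]=\langle\cdot,f\rangle f$. In the Hilbert space of Hilbert–Schmidt operators, $\langle\Pi[f],\Pi[\varphi]\rangle=|\langle f,\varphi\rangle|^2$. Fix a compact neighbourhood $O$ of the identity. Define two operator-valued functions on $\Gamma\backslash G$:
$$\mathcal F_\nu(g)=\sum_{\delta\in\Gamma}1_{\Omega O}(\delta g)\,\Pi[U(\delta g)f_\nu],\qquad \mathcal G_\nu(g)=\sum_{\delta\in\Gamma}1_O(k^{-1}\delta g)\,\Pi[U(k^{-1}\delta g)\varphi_\nu].$$
Unfolding $\mathcal G_\nu$ gives
$$\langle T_m\mathcal F_\nu,\mathcal G_\nu\rangle=\int_O\sum_{\gamma\in\mathcal M_m}1_{\Omega O}(\gamma kh)\,|\langle U(\gamma kh)f_\nu,U(h)\varphi_\nu\rangle|^2\,dh .$$
All terms are nonnegative, and $U(\gamma kh)=U(h)U(\gamma k)$. So this is at least $\operatorname{vol}(O)$ times the sum in (5).

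By the counting fact above, $\|\mathcal F_\nu\|_2\lesssim1$. Also $\|\mathcal G_\nu\|_1\lesssim1$ and $\|\mathcal G_\nu\|_\infty\lesssim\operatorname{ht}(k)$, so $\|\mathcal G_\nu\|_2\lesssim\operatorname{ht}(k)^{1/2}$.

The integral of $\mathcal F_\nu$ is the positive operator $\int_{\Omega O}\Pi[U(g)f_\nu]\,dg$. Its trace is bounded, and its operator norm tends to zero by Lemma 5. Hence its Hilbert–Schmidt norm tends to zero. The constant component of $\mathcal F_\nu$ therefore contributes nothing in the limit, and the Hecke bound completes Step 1.

**Step 2.** Put $y=\operatorname{ht}(k)$. If $y<1$, Step 1 suffices. Otherwise, let $m'=3^j$ be the largest power of 3 not exceeding $y$. It divides $m$.

Choose $\delta\in\Gamma$ with $\operatorname{Im}(\delta ko)=y$. Represent $\Gamma\backslash\mathcal M_{m'}$ by the matrices $\gamma_1=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)\delta$ with $ad=m'$ and $0\le b<d$. Since $ay/d\ge1$, we have $\operatorname{ht}(\gamma_1k)=ay/d$.

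By the Smith normal form, each $\gamma\in\mathcal M_m$ can be written as $\gamma_2\gamma_1$, with $\gamma_2\in\mathcal M_{m/m'}$ and $\gamma_1$ one of these representatives. Apply Step 1 to each pair $(m/m',\gamma_1k)$. The left side of (5) is then at most a constant times
$$\Big(\frac m{m'}\Big)^\alpha\sum_{ad=m'}d\sqrt{\frac{ay}d}=(j+1)\Big(\frac m{m'}\Big)^\alpha\sqrt{m'y}\lesssim m^\alpha y^{0.39}\log(2+y)\lesssim m^\alpha y^{0.4}.\qquad∎$$

## 5. Proof of Theorem 1

For an operator $\mathcal L$ on a Banach space, let $\|\mathcal L\|_{\rm ess}$ be its distance from the compact operators. Let $r_{\rm ess}(\mathcal L)=\lim\|\mathcal L^n\|_{\rm ess}^{1/n}$. If $|z|>r_{\rm ess}(\mathcal L)$, then $z-\mathcal L$ is Fredholm of index zero. In particular, such a $z$ is in the spectrum only if it is an eigenvalue.

### 5.1. Cells

Fix a maximal 1-separated subset of the hyperbolic plane. Partition $\operatorname{supp}p_n$ into nonempty *cells* $B$ by assigning each $\gamma$ to a point of this subset within distance 1 of $\gamma^{-1}o$. Write the point attached to $B$ as $k_Bo$, with $k_B\in G$. For $\gamma\in B$, the element $\gamma k_B$ lies in the fixed compact set
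$$\Omega=\{g:\operatorname{dist}(o,go)\le1\}.$$
Put
$$D_B=\operatorname{dist}(o,k_Bo),\qquad J_B(x)=J(k_B^{-1},x),$$
$$P_B=\sum_{\gamma\in B}p_n(\gamma),\qquad E_B=\sum_{\gamma\in B}p_n(\gamma)^2m(\gamma)^\alpha .$$
Since $e^{D_B}\le e\cdot2.3^n$, we may take $n$ so large that $e^{D_B}\le3^n$ and $\operatorname{ht}(k_B)\le3^n$ for all $B$. All estimates below are uniform in $B$.

For $\gamma\in B$, the function $J(\gamma,\cdot)$ is comparable to $J_B$, and $\max J_B=e^{D_B}$. Thus Proposition 4 gives
$$\sum_BE_B\lesssim0.656^n,\qquad E_B\lesssim0.99^ne^{-2.4D_B}. \tag{6}$$

As a function of the point $ko$, the quantity $J(k^{-1},x)$ is the Poisson kernel. It changes by a bounded factor on discs of radius $1/2$, and it has mean 1 on each circle centred at $o$. Comparing the sum over cells with an area integral gives
$$\sum_Be^{-D_B}J_B(x)\lesssim\int_0^{2n}e^{-t}\sinh t\,dt\lesssim n. \tag{7}$$
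Integrating in $x$, we also get $\sum_Be^{-D_B}\lesssim n$.

**Lemma 7.** *For $r\ge1$ and $2<q<\infty$, the operator norms on $L^q(\mathbf P)$ satisfy*
$$\sum_Be^{-D_B}\big(e^{rD_B}P_B\big)^q\lesssim\|\mathcal L_r^n\|^q, \tag{8}$$
$$\|\mathcal L_r^n\|_{\rm ess}^q\lesssim n^q\sum_Be^{(rq-0.6)D_B}E_BP_B^{q-2}. \tag{9}$$

*Proof.* We have $(\mathcal L_r^n1)^q\gtrsim\sum_BP_B^qJ_B^{rq}$, and $J_B\ge e^{D_B}/2$ on an arc of length $e^{-D_B}$. Integrating gives (8).

For (9), define
$$Q_Bf(y)=\sum_{\gamma\in B}p_n(\gamma)\,J(\gamma k_B,y)^{r-1/2}\,\big(U(\gamma k_B)f\big)(y).$$
By the cocycle identity,
$$\mathcal L_r^nf(x)=\sum_BJ_B(x)^r\,(Q_Bf)(k_B^{-1}x).$$
Now $J_B^r\le(e^{-D_B}J_B)\,e^{rD_B}$. Apply Hölder's inequality with the weights $e^{-D_B}J_B(x)$, use (7), and change variables to $y=k_B^{-1}x$. This gives
$$\|\mathcal L_r^nf\|_q^q\lesssim n^{q-1}\sum_Be^{(rq-1)D_B}\|Q_Bf\|_q^q. \tag{10}$$

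Let $K_\nu$ be convolution with the $\nu$-th Fejér kernel. It has finite rank, and
$$\|Q_B(I-K_\nu)\|_{L^\infty\to L^\infty}\lesssim P_B .$$
We claim that
$$\limsup_{\nu\to\infty}\|Q_B(I-K_\nu)\|_{L^2\to L^2}^2\lesssim n\,e^{0.4D_B}E_B. \tag{11}$$

To see this, take any unit vectors $f'_\nu,\varphi_\nu\in L^2$. The vectors $f_\nu=(I-K_\nu)f'_\nu$ have norm at most 1 and tend weakly to zero. For $\omega\in\Omega$, the $j$-th Fourier coefficient of the smooth function $J(\omega,\cdot)^{r-1/2}$ is $O((1+j^2)^{-1})$, uniformly in $\omega$. Therefore
$$|\langle Q_Bf_\nu,\varphi_\nu\rangle|\lesssim\sum_{j\in\mathbb Z}\frac1{1+j^2}\sum_{\gamma\in B}p_n(\gamma)\,\big|\langle U(\gamma k_B)f_\nu,\,e^{-2ijy}\varphi_\nu\rangle\big| .$$
Each inner sum is at most 1. Split it according to the at most $n+1$ values of $m(\gamma)$, and apply Cauchy–Schwarz and Proposition 6 to each part. Its upper limit is then $\lesssim(n\,e^{0.4D_B}E_B)^{1/2}$. Summing over $j$, by dominated convergence, proves (11).

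The Riesz–Thorin theorem now gives
$$\limsup_{\nu\to\infty}\|Q_B(I-K_\nu)\|_{L^q\to L^q}^q\lesssim n\,e^{0.4D_B}E_BP_B^{q-2}.$$
There are finitely many cells, and $\mathcal L_r^nK_\nu$ is compact. Inserting this bound in (10) proves (9). ∎

### 5.2. First application: no cell is too heavy

Fix $0<\eta\le1/300$ small enough for Lemma 3(a).

**Lemma 8.** *For every $\varepsilon>0$,*
$$P_B\lesssim_\varepsilon e^{-(1+\eta)D_B}\,e^{(\ell\eta+\varepsilon)n}.$$

*Proof.* Let $r=1+\eta$ and $2<q<\infty$. Let $\varrho_q$ be the spectral radius of $\mathcal L_r$ on $L^q$. Insert the second bound of (6) in (9). Then use $e^{D_B}\le3^n$, the inequality $t^{q-2}\le1+t^q$, and (8). We obtain
$$\begin{aligned}\|\mathcal L_r^n\|_{\rm ess}^q&\lesssim n^q\,0.99^n\sum_Be^{2\eta D_B}\,e^{-D_B}\big(e^{rD_B}P_B\big)^{q-2}\\ &\lesssim n^q\,(0.99\cdot9^\eta)^n\,\big(n+\|\mathcal L_r^n\|^q\big).\end{aligned}$$
Since $0.99\cdot9^{1/300}<1$, it follows that $r_{\rm ess}(\mathcal L_r)<\max(1,\varrho_q)$.

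Suppose that $\varrho_q>1$. Then $\mathcal L_r$ has an eigenfunction $f\in L^q\subset L^1$ whose eigenvalue has modulus $\varrho_q$. Using $J(\gamma,x)^r\le\|\gamma\|^{2\eta}J(\gamma,x)$ and Lemma 3(a),
$$\varrho_q^n\|f\|_1=\|\mathcal L_r^nf\|_1\le\sum_\gamma p_n(\gamma)\|\gamma\|^{2\eta}\,\|f\|_1\le2e^{\ell\eta n}\|f\|_1 .$$
So in all cases $\varrho_q\le e^{\ell\eta}$.

Keeping a single term in (8) gives $e^{rD_B}P_B\lesssim3^{n/q}\|\mathcal L_r^n\|$. Choose $q$ with $(\log3)/q<\varepsilon$ and apply the spectral radius formula. ∎

### 5.3. Second application: a Sobolev space of continuous functions

Set
$$q=2+\frac{2.41}\eta,\qquad s=\frac{1.01}q .$$
Apply (9) with $r=1+s$, and bound $P_B$ by Lemma 8. The coefficient of $D_B$ in the exponent is
$$(1+s)q-0.6-(1+\eta)(q-2)=0 .$$
The first bound of (6) therefore gives
$$\|\mathcal L_{1+s}^n\|_{\rm ess}^q\lesssim_\varepsilon n^q\,0.656^n\,e^{(2.41\ell+(q-2)\varepsilon)n}.$$
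Since $\varepsilon$ is arbitrary and $0.656\,e^{2.41\cdot0.174}=0.9977\ldots<1$, we conclude that
$$r_{\rm ess}(\mathcal L_{1+s}\text{ on }L^q)<1. \tag{12}$$

Let $\mathcal D=(1-\partial_x^2)^{1/2}$, and let $H^{s,q}=\mathcal D^{-s}L^q(\mathbf P)$ be the Sobolev space. Because $s>1/q$, it embeds in $C^\beta$ for $0<\beta<s-1/q$.

We transfer (12) to this space by the standard pseudodifferential calculus [T]. Write $C_gf=f\circ g$. The operator $C_g\mathcal D^{-s}C_g^{-1}$ has principal symbol $J(g,x)^s|\xi|^{-s}$. Hence
$$\mathcal D^s\,J(g,\cdot)\,C_g\,\mathcal D^{-s}=\big(J(g,\cdot)^{1+s}+\text{an operator of order }-1\big)\,C_g .$$
Operators of order $-1$ are compact on $L^q(\mathbf P)$. So $\mathcal D^s\mathcal L_1\mathcal D^{-s}-\mathcal L_{1+s}$ is compact. By (12), $I-\mathcal L_1$ is Fredholm of index zero on $H^{s,q}$.

### 5.4. The density

The range of $I-\mathcal L_1$ consists of functions of integral zero, so this operator is not surjective on $H^{s,q}$. It therefore has a nonzero kernel element $f\in C^\beta$.

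We have $|f|\le\mathcal L_1|f|$, and the two sides have the same integral. So they are equal. Thus $\psi=|f|/\int|f|$ is a Hölder continuous probability density with $\mathcal L_1\psi=\psi$. It is $S_3$-invariant, as is every function in the range of $\mathcal L_1$.

The zero set of $\psi$ is closed, and each $R_{ik}$ maps it into itself. In the coordinates $(e_1,e_2)$,
$$R_{23}=\begin{pmatrix}0&2\\-3&-4\end{pmatrix},\qquad \frac{(\operatorname{tr}R_{23})^2}{\det R_{23}}=\frac83 .$$
This number lies in $(0,4)$ and is not an algebraic integer. So $R_{23}$ acts on $\mathbf P$ as a conjugate of an irrational rotation, and all its forward orbits are dense. Hence $\psi$ has no zeros.

The arc $\{(x,1-x,-1):0\le x\le1/2\}$ is a fundamental domain for $S_3$ on $\mathbf P$, and the shape $x$ parametrizes it diffeomorphically. So the image of $\psi$ under the shape map has a strictly positive $C^\beta$ density on $[0,1/2]$. This image is stationary for the flat chain, so it equals $\mu$ by uniqueness [DM]. ∎

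## 6. Proof of Theorem 2

In this section $c>0$ may decrease from line to line. All constants are independent of the initial triangle.

**Coupling.** Let $f\in V\otimes\mathbb C$ be a unit vector, with ordered squared edge lengths $b_1\le b_2\le b_3$. Its shape is
$$X=\frac{b_3+b_1-b_2}{2b_3},\qquad Y=\frac{|\operatorname{Im}(f_1\bar f_2)|}{b_3},$$
and $b_3\ge1/3$. So the shape is Lipschitz for the projective distance $|f\wedge f'|/(|f||f'|)$.

Let the unit vector $f$ represent $\triangle_0$. Let $w\in V$ be an independent unit vector whose direction has density $\psi$. The flat triangle $g_nw$ has shape $(Z_n,0)$, where $Z_n$ has law $\mu$. Since $g_n$ is normalized to have determinant $\pm1$,
$$|X_n-Z_n|+Y_n\lesssim|g_nf|^{-1}|g_nw|^{-1}.$$
The real or the imaginary part of $f$ has norm at least $1/\sqrt2$. Lemma 3(b), the Cauchy–Schwarz inequality and Markov's inequality therefore give
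$$\mathbb P\big(|X_n-Z_n|+Y_n>e^{-cn}\big)\lesssim e^{-cn}. \tag{13}$$
Since $\rho$ is bounded, (a) follows.

**The angle.** We have
$$\pi-A_n=\arctan\frac{Y_n}{X_n}+\arctan\frac{Y_n}{1-X_n}.$$
The inequalities $t/(1+t)\le\arctan t\le t$ give
$$X_n(1-X_n)\le\frac{Y_n}{\pi-A_n}\le\frac{(X_n+Y_n)(1-X_n+Y_n)}{1+2Y_n}\le X_n(1-X_n)+Y_n .$$
Because $\rho$ is bounded, the distribution function of $Z_n(1-Z_n)$ is $\frac12$-Hölder. So (13) implies, uniformly in $t\ge1$,
$$\mathbb P(\pi-A_n>tY_n)=\mu\{z:z(1-z)<1/t\}+O(e^{-cn}). \tag{14}$$
By Theorem 1, the main term equals $\rho(0)/t+O(t^{-1-\beta})$, and it is comparable to $1/t$ for all $t\ge1$. This proves the first part of (c).

**The summability tests.** Let $\mathcal E_n$ be the event $\{X_n\in I_n\}$ in case (b), or the event $\{\pi-A_n>t_nY_n\}$ in case (c). Let $u_n$ be the corresponding main term in (a) or (14). By Theorem 1, $u_n$ is comparable to $|I_n|$ or to $1/t_n$, respectively. Also $\mathbb P(\mathcal E_n)=u_n+O(e^{-cn})$.

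If $\sum u_n<\infty$, the Borel–Cantelli lemma shows that almost surely only finitely many $\mathcal E_n$ occur.

Suppose that $\sum u_n=\infty$. Children of non-flat triangles are non-flat, and our estimates are uniform in the initial triangle. So for $j<n$ the Markov property gives
$$\mathbb P(\mathcal E_n\mid\triangle_0,\dots,\triangle_j)=u_n+O(e^{-c(n-j)}).$$
Hence
$$|\operatorname{Cov}(1_{\mathcal E_j},1_{\mathcal E_n})|\lesssim\mathbb P(\mathcal E_j)\,e^{-c(n-j)}.$$
The count $S_N=\sum_{n\le N}1_{\mathcal E_n}$ therefore satisfies $\operatorname{Var}S_N\lesssim\mathbb ES_N$.

Let $N_j$ be the first $N$ with $\mathbb ES_N\ge j^2$. Chebyshev's inequality and the Borel–Cantelli lemma give $S_{N_j}/\mathbb ES_{N_j}\to1$ almost surely. Since $S_N$ is nondecreasing and $\mathbb ES_{N_{j+1}}/\mathbb ES_{N_j}\to1$, we conclude that almost surely
$$S_N\sim\mathbb ES_N\sim\sum_{n\le N}u_n .$$
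This completes the proof of (b) and (c). ∎
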